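\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumptions}[theorem]{Assumptions}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\tP}{\widetilde{\mathbb P}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\fG}{\mathfrak G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title{Dynamical Large Deviations of the Toda Lattice\\ via Random Scattering Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the infinite Toda lattice started from two thermal states joined at the origin. Temperatures, mean velocities and pressures are arbitrary, and thermal equilibrium is a special case. We prove two large deviation principles, with speed equal to the elapsed time. The first concerns the displacement of a particle together with the transported momentum, energy and spectral charges. Its rate function is the minimum of an explicit entropy functional, so it gives the full counting statistics of the lattice. The second concerns the space-time profile of the charges. It shows that every fluctuation of exponential probability is an atypical initial condition which then evolves by the kinetic equation of the soliton gas. This is the basic postulate of ballistic macroscopic fluctuation theory. No smallness of the density is needed. The proofs rest on the fact that, to exponential accuracy, a thermal state is a gas with independent eigenvalues and independent norming constants.
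\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Background and motivation}

The kinetic theory of Zakharov \cite{Zak} and El \cite{El} describes a random integrable wave field as a gas of solitons which shift each other when they collide. A natural way to test it is to make the scattering data random. For the focusing Schr\"odinger equation this was done in \cite{GGMN}. For the Toda lattice, Mazzuca and Piorkowski \cite{MP} took $N$ solitons with independent eigenvalues and independent norming constants. They proved that on scales of order $\log N$ the solution self-averages to a condensate, which satisfies the nonlinear dispersion relations. The data that do not self-average form a set of small probability, and their analysis discards it.

For thermal states the same kinetic picture is called generalized hydrodynamics \cite{BCDF,CDY}. It was worked out for the Toda lattice by Doyon \cite{DoyToda} and Spohn \cite{Spohn}. Aggarwal proved the asymptotic scattering relation in equilibrium \cite{Agg1} and, at small density, found the effective velocities \cite{Agg2}. Also at small density, Aggarwal and Nicoletti obtained the Gaussian fluctuations of currents in equilibrium \cite{AN1} and the hydrodynamic limit out of equilibrium \cite{AN2}.

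After the law of large numbers and the central limit theorem, the remaining question is how self-averaging fails. What is the probability of an atypical current over a long time, and what does the lattice do on that event? In physics this is the problem of full counting statistics \cite{DM,MBHD}. Ballistic macroscopic fluctuation theory \cite{BMFT,KUSD} answers it by postulating that only the initial state fluctuates, and that the Euler equations hold even on events of exponentially small probability.

For the Toda lattice, the known large deviation principles are static. They concern the spectrum of the Lax matrix \cite{GM,GGKL}. Dynamical rate functions have been found for hard point particles \cite{HSD}, for the box-ball automaton \cite{KMP}, and for hard spheres in the limit of zero density \cite{BGSS}. To our knowledge, none has been established for an anharmonic Hamiltonian chain.

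\begin{quote}
The goal of this paper is to prove the dynamical large deviation principle for the Toda lattice, at every density and arbitrarily far from equilibrium, and to compute its rate function.
\end{quote}

\subsection{The model}

The Toda lattice is the system
\begin{equation}\label{toda}
\dot q_j=p_j,\qquad \dot p_j=a_{j-1}^2-a_j^2,\qquad a_j=e^{(q_j-q_{j+1})/2},\qquad j\in\mathbb Z .
\end{equation}
Its Lax matrix $L$ is symmetric and tridiagonal, with $L_{jj}=p_j$ and $L_{j,j+1}=a_j$.

\begin{assumptions}[Two thermal states]\label{ass}
Fix $\beta_\pm>0$, $P_\pm>0$ and $u_\pm\in\R$. At time $0$ all the $p_j$ and $a_j$ are independent.
\begin{enumerate}
\item $p_j$ is Gaussian. It has mean $u_-$ and variance $1/\beta_-$ for $j\le0$, and mean $u_+$ and variance $1/\beta_+$ for $j\ge1$.
\item $a_j^2$ is Gamma distributed. Its shape and rate are $(P_-,\beta_-)$ for $j<0$, $(P_+,\beta_+)$ for $j>0$, and $(P_+,\frac12(\beta_-+\beta_+))$ for $j=0$.
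\end{enumerate}
\end{assumptions}

Almost surely the solution exists for all times, as a limit of finite open chains \cite[Prop.~4.7]{Agg1}. Each function $\varphi$ defines a conserved charge with density $\varphi(L)_{jj}$. The choices $\varphi=\lambda$ and $\varphi=\lambda^2/2$ give momentum and energy. We study the integrated current
\begin{equation}\label{J}
J_{k,s}(\varphi)=\sum_{j=1}^k\varphi(L(s))_{jj}-\int_0^s a_0(s')\,\varphi(L(s'))_{01}\,ds',
\end{equation}
where $\sum_{j=1}^k$ means $-\sum_{j=k+1}^0$ if $k\le0$. Let $\Pi_k$ be the projection on the sites $j\le k$. On a finite chain the Lax equation gives
\[
J_{k,s}(\varphi)=\tr\Pi_k\varphi(L(s))-\tr\Pi_0\varphi(L(0)).
\]
So $J_{k,s}(\varphi)$ is the charge that crosses the segment from $(0,0)$ to $(k,s)$ from right to left. We use test functions in $\mathcal T=C_c^\infty(\R)+\R\lambda$, and treat the energy separately.

Put $V_\pm(\lambda)=\beta_\pm(\lambda^2/2-u_\pm\lambda)$. The two states enter the results through the functions
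\[
n_\pm(\lambda)=\sqrt{\frac{\beta}{2\pi}}\;\Gamma(P)\,e^{-\beta(\lambda-u)^2/2}\,
\Big|\int_0^\infty y^{P-1}e^{-y^2/2+i\sqrt\beta(\lambda-u)y}\,dy\Big|^{-2},
\]
where $(\beta,P,u)=(\beta_\pm,P_\pm,u_\pm)$. We only need that they are positive, smooth, rapidly decaying solutions of the thermodynamic Bethe ansatz equation \cite{ABG,Spohn,GM}
\begin{equation}\label{TBA}
\log n_\pm(\lambda)=\mathrm{const}-V_\pm(\lambda)+2\int\log|\lambda-\mu|\,n_\pm(\mu)\,d\mu,\qquad \int n_\pm=P_\pm .
\end{equation}

\subsection{Summary of the main results}

Let $\mathcal S$ be the set of real functions $\sigma$ on $\R$ with
\[
\int(1+\lambda^2)|\sigma|\,d\lambda<\infty,\qquad \iint\big|\log|\lambda-\mu|\,\sigma(\lambda)\sigma(\mu)\big|\,d\lambda\,d\mu<\infty .
\]
For $\xi,t\in\R$ and $\sigma\in\mathcal S$ put
\begin{equation}\label{D}
D(\lambda)=\xi-t\lambda+2\int\log|\lambda-\mu|\,\sigma(\mu)\,d\mu .
\end{equation}
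With $t=1$, define
\begin{equation}\label{I}
I(\xi,\sigma)=\int\Big(|\sigma|\log\frac{|\sigma|}{n_{\sgn D}\,|D|}-|\sigma|+n_{\sgn D}\,|D|\Big)\,d\lambda
\end{equation}
if $\sigma D>0$ almost everywhere on $\{\sigma\ne0\}$, and $I(\xi,\sigma)=\infty$ otherwise. Finally let $c(v)=\beta_+v$ for $v\ge0$ and $c(v)=\beta_-|v|$ for $v\le0$.

\begin{theorem}[Full counting statistics]\label{thm1}
Under Assumptions \ref{ass}, fix $x\in\R$ and $\varphi_1,\dots,\varphi_d\in\mathcal T$, $d\ge0$, and let $k=\lfloor xN\rfloor$. As the time $N$ tends to infinity, the vector
\[
O_N=\frac1N\Big(q_k(N)-q_0(0),\ J_{k,N}(\varphi_1),\dots,J_{k,N}(\varphi_d),\ J_{k,N}(\lambda^2/2)\Big)
\]
satisfies the large deviation principle in $\R^{d+2}$ with speed $N$ and good rate function
\[
\cI(\xi,z,e)=\inf\Big\{I(\xi,\sigma)+c\Big(e-\frac12\int\lambda^2\sigma\Big):\ \sigma\in\mathcal S,\ \int\sigma=x,\ \int\varphi_i\sigma=z_i\Big\}.
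\]
\end{theorem}

The second theorem explains this formula. Let $n(\lambda,X)=n_{\sgn X}(\lambda)$. For a density $f\ge0$ on $\R^2$ let
\[
H(f)=\iint\Big(f\log\frac fn-f+n\Big)\,d\lambda\,dX ,
\]
and let $H=\infty$ on measures that have no density. We say that $(\xi,\sigma)\in\R\times\mathcal S$ solves the \emph{scattering relation} for $f$ at $(x,t)$ if, with $D$ as in \eqref{D},
\begin{equation}\label{SR}
\sigma(\lambda)=\int_0^{D(\lambda)}f(\lambda,X)\,dX\quad\text{for a.e.\ }\lambda,\qquad\int\sigma=x .
\end{equation}
This is the kinetic equation in integrated form \cite{DSY,HD}; see Section \ref{sec:NDR}. The function $f$ is the initial density of solitons, in coordinates in which they move freely.

\begin{theorem}[Space-time profiles]\label{thm2}
If $H(f)<\infty$, then \eqref{SR} has a solution at every $(x,t)\in\R^2$, and its component $\sigma=\sigma^f_{x,t}$ is unique. Under Assumptions \ref{ass}, for any points $(x_i,t_i)$ and any $\varphi_i\in\mathcal T$, $1\le i\le d$, the vector
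$\big(N^{-1}J_{\lfloor x_iN\rfloor,\,t_iN}(\varphi_i)\big)_{i\le d}$
satisfies the large deviation principle with speed $N$ and good rate function
\[
z\longmapsto\inf\Big\{H(f):\ \int\varphi_i\,\sigma^f_{x_i,t_i}=z_i\ \text{ for all } i\Big\}.
\]
\end{theorem}

In particular, profiles that are incompatible with the kinetic equation have superexponentially small probability.

\begin{corollary}\label{cor}
\begin{enumerate}
\item $\cI$ has exactly one zero. It is the vector $(\xi,\int\varphi_i\sigma,\frac12\int\lambda^2\sigma)$, where $(\xi,\sigma)$ is the unique solution of $\sigma=n_{\sgn D}D$, $\int\sigma=x$. Hence $O_N$ concentrates at this point exponentially fast.
\item If $x=0$, $d=0$ and $u_\pm=0$, the Gallavotti--Cohen symmetry holds:
\[
\cI(-\xi,-e)=\cI(\xi,e)+(\beta_--\beta_+)\,e+(P_--P_+)\,\xi .
\]
\end{enumerate}
\end{corollary}

\begin{remark}
The term $c$ describes condensation. A single soliton with eigenvalue of order $\sqrt N$ carries a macroscopic energy, at a cost linear in that energy. The charges $\lambda^p$ with $p\ge3$ have heavier than exponential tails already at time zero, and we do not treat them.
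\end{remark}

\begin{remark}
Take $x=0$ and delete the logarithmic term from \eqref{D}. The minimum of \eqref{I} over $\sigma$ becomes $(\sqrt{A_+}-\sqrt{A_-})^2$, where $A_\pm=\int n_\pm(\lambda)\,(\xi-\lambda)_\pm\,d\lambda$. For $n_+=n_-$ this is the rate function of a tagged hard point particle \cite{HSD}. Thus the whole effect of the Toda interaction is contained in \eqref{TBA} and \eqref{D}.
\end{remark}

\subsection{Idea of the proof}

The tau function of a finite chain is a sum over sets of eigenvalues. As in Lax--Levermore theory \cite{LL,DMcL} we select its largest term, a weighted Fekete set. We use this set to assign a position to each eigenvalue. These positions satisfy an exact, deterministic scattering relation, and they locate the Toda particles up to $O(\log N)$. Other definitions of soliton positions, and scattering relations for them, are due to Aggarwal \cite{Agg1} and Doyon \cite{DoyKdV}. Ours needs no localization of eigenvectors, so it remains usable on rare events.

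Next we let the pressure decrease linearly to zero on both sides of the origin, over about $N^{1.9}$ sites. Such a ramp underlies the matrix model of Dumitriu and Edelman \cite{DE}, and Spohn used it to compute the Toda free energy \cite{Spohn}. Our ramp is too gentle to affect large deviations at speed $N$. It turns the pressure term of the Gibbs weight into a very small power of a ratio of tau functions. As a result the eigenvalues and positions are essentially independent, as in \cite{MP}. The difference is that our norming constants are spread over exponential scales. The rate function $H$ is then that of a Poisson process. A reduction to free particles was proposed on physical grounds in \cite{KUSD}.

Section \ref{sec:det} contains two deterministic estimates. In Section \ref{sec:law} we find the law of the scattering data. In Section \ref{sec:limit} we pass to the limit in the scattering relation on a good set of data. Section \ref{sec:prob} proves Theorems \ref{thm1} and \ref{thm2}, and Section \ref{sec:NDR} proves Corollary \ref{cor}. Appendix \ref{app} reduces the infinite lattice to the finite chain. Constants $C$ never depend on $N$.

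\section{Two deterministic estimates}\label{sec:det}

Consider an open chain on $m$ consecutive sites. Throughout this section $m\le N^2$ and $\|L\|\le N$. Let $\lambda_1,\dots,\lambda_m$ be the eigenvalues of $L$, which are simple, and let $\psi_l$ be the unit eigenvectors. With $j_0$ the leftmost site, put
\[
w_l=e^{-q_{j_0}}\psi_l(j_0)^2,\qquad d_l=\min\big(1,\ \min_{i\ne l}|\lambda_l-\lambda_i|\big).
\]
For $S\subset\{1,\dots,m\}$ let $\Delta(S)=\prod_{i<l\in S}|\lambda_i-\lambda_l|$ and $W(S)=\Delta(S)^2\prod_{l\in S}w_l$. We use three classical facts \cite{Moser,Deift,DE}.
\begin{enumerate}
\item[(F1)] The map $(q,p)\mapsto(\lambda,\log w)$ is a bijection onto $\{\lambda_1<\dots<\lambda_m\}\times\R^m$ with constant Jacobian.
\item[(F2)] Under the flow, $\lambda_l$ is constant and $w_l(s)=e^{-s\lambda_l}w_l(0)$.
\item[(F3)] Let $\kappa$ be the number of sites $j\le k$. Then
\[
\tau_k:=\exp\Big(-\sum_{j\le k}q_j\Big)=\sum_{|S|=\kappa}W(S).
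\]
If $\kappa<m$, the monic polynomial of degree $\kappa$ with least norm in $L^2(\sum w_l\delta_{\lambda_l})$ is the characteristic polynomial of the block $L_k$ of $L$ on the sites $j\le k$. Its squared norm is $e^{-q_{k+1}}$.
\end{enumerate}

\subsection{Positions of the solitons}

Let $0<\kappa<m$. A \emph{Fekete set} at the site $k$ is a maximizer $S$ of $W$ among the sets of size $\kappa$. The associated \emph{positions} are
\begin{equation}\label{Z}
Z_l=-\log w_l-2\sum_{i\in S\setminus\{l\}}\log|\lambda_l-\lambda_i|
=\log\frac{W(S\setminus\{l\})}{W(S\cup\{l\})},\qquad 1\le l\le m .
\end{equation}
The next lemma says that $S$ is the set of solitons to the left of the particle $k$.

\begin{lemma}\label{fekete}
Let $S$ be a Fekete set at $k$, and let $\pi_l=\|\Pi_k\psi_l\|^2$.
\begin{enumerate}
\item[(a)] $|\max_{l\in S}Z_l-q_k|\le C\log N$ and $\min_{l\notin S}Z_l\ge q_k-C\log N$.
\item[(b)] For $\varphi\in C_c^\infty(\R)$ and $R\ge1$,
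$\big|\tr\Pi_k\varphi(L/R)-\sum_{l\in S}\varphi(\lambda_l/R)\big|\le C_\varphi\log N$.
\item[(c)] $|\pi_l-\mathbf 1_S(l)|\le N^Cd_l^{-2}e^{-|Z_l-q_k|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\omega_T(z)=\prod_{l\in T}(z-\lambda_l)$.

(a) A monic polynomial $Q$ of degree $|T|-1$ satisfies $1=\sum_{l\in T}Q(\lambda_l)/\omega_T'(\lambda_l)$. By Cauchy--Schwarz,
\[
1\le\|Q\|^2\sum_{l\in T}\frac{W(T\setminus\{l\})}{W(T)} .
\]
Take $Q$ of least norm. For $T=S\cup\{j\}$ with $j\notin S$, the maximality of $S$ gives $1\le me^{Z_j-q_{k+1}}$. For $T=S$ we get $1\le e^{-q_k}\sum_{i\in S}e^{Z_i}$. On the other hand, for $i\in S$,
\[
e^{-q_k}\le\|\omega_{S\setminus\{i\}}\|^2=\sum_{l\notin S\setminus\{i\}}\frac{W((S\setminus\{i\})\cup\{l\})}{W(S\setminus\{i\})}\le me^{-Z_i}.
\]
Therefore
\begin{equation}\label{sharp}
\big|\max_{i\in S}Z_i-q_k\big|\le\log m,\qquad \min_{j\notin S}Z_j\ge q_{k+1}-\log m .
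\end{equation}
Since $a_k\le\|L\|\le N$, we have $q_{k+1}\ge q_k-2\log N$, and (a) follows.

(b) Let $Q(z)=\det(z-L_k)$. By \eqref{sharp}, the residue of $Q/\omega_S$ at $\lambda_i$ has square at most $\|Q\|^2e^{Z_i}\le ma_k^2$. Hence $|Q/\omega_S|\le1+m^{3/2}a_k/|\Im z|$.

For the reverse bound, expand $\omega_S=Q+\sum_{r<\kappa}c_r\mathsf p_r$ in the orthonormal polynomials. By \eqref{sharp},
\[
\sum c_r^2\le\|\omega_S\|^2=\sum_{j\notin S}e^{-Z_j}\le m^2\|Q\|^2 .
\]
By the three-term recurrence, $z-L_k$ maps the vector $(\mathsf p_r(z))_{r<\kappa}$ to $a_kQ(z)/\|Q\|$ times a unit vector. Hence $|\omega_S/Q|\le1+ma_k/|\Im z|$.

So the function $\log|Q/\omega_S|$, which is harmonic off $\R$, is bounded in modulus by $\log(1+N^4/|\Im z|)$. The interior gradient estimate then bounds $Q'/Q-\omega_S'/\omega_S$. Moreover $\Pi_k(z-L)^{-1}\Pi_k-(z-L_k)^{-1}$ has rank one and norm at most $2/|\Im z|$. Together,
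\[
\Big|\tr\Pi_k(z-L)^{-1}-\sum_{l\in S}\frac1{z-\lambda_l}\Big|\le\frac{C}{|\Im z|}\log\Big(2+\frac{N^4}{|\Im z|}\Big).
\]
The same bound holds with $L/R$ and $\lambda_l/R$ in place of $L$ and $\lambda_l$. Now apply the Helffer--Sj\"ostrand formula, using a compactly supported extension of $\varphi$ whose $\bar\partial$-derivative is $O(|\Im z|)$.

(c) The number $\pi_l$ is the maximum of $w_lg(\lambda_l)^2/\|g\|^2$ over polynomials $g$ of degree less than $\kappa$. Let $g_i$, $i\in S$, be the Lagrange basis for the nodes in $S$. For $j\notin S$,
\[
A_{ij}:=\frac{w_jg_i(\lambda_j)^2}{w_i}=\frac{e^{Z_i-Z_j}}{(\lambda_i-\lambda_j)^2}.
\]
Interpolation and Cauchy--Schwarz give $\pi_j\le\sum_iA_{ij}$. The choice $g=g_i$ gives $1-\pi_i\le\sum_jA_{ij}$. It remains to insert (a).
\end{proof}

\subsection{An electrostatic inequality}

Let $\nu_\pm=n_\pm/P_\pm$ and $h_\pm(z)=\int\log|z-\mu|\,\nu_\pm(\mu)\,d\mu$. The kernel
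\[
K_\pm(\lambda,\mu)=\log|\lambda-\mu|-h_\pm(\lambda)-h_\pm(\mu)+\int h_\pm\nu_\pm
\]
has mean zero under $\nu_\pm$ in each variable. The following is a form of Onsager's lemma \cite{Ons}.

\begin{lemma}\label{onsager}
For any $\cC\subset\{1,\dots,m\}$ and any signs $\eps_l$,
\begin{align}
\sum_{i\ne l\in\cC}\eps_i\eps_lK_\pm(\lambda_i,\lambda_l)&\le\sum_{l\in\cC}\log\frac{N^C}{d_l},\label{ons1}\\
\sum_{i\ne l\in\cC}\eps_i\eps_l\log|\lambda_i-\lambda_l|&\le\sum_{l\in\cC}\log\frac{N^C}{d_l}+C\Big|\sum_{l\in\cC}\eps_l\Big|\sum_{l\in\cC}(1+|\lambda_l|).\label{ons2}
\end{align}
\end{lemma}

\begin{proof}
Let $\alpha_l$ be the uniform probability measure on the circle in $\mathbb C$ with center $\lambda_l$ and radius $d_lN^{-4}$. The measure $\sum\eps_l(\alpha_l-\nu_\pm)$ has mass zero, so its logarithmic energy is nonnegative. That is,
\[
\sum_{i,l}\eps_i\eps_l\iint K_\pm\,d\alpha_i\,d\alpha_l\le0 .
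\]
For $i\ne l$ the integral equals $K_\pm(\lambda_i,\lambda_l)+O(N^{-2})$, by the mean value property and the $\frac12$-H\"older continuity of $h_\pm$. For $i=l$ it equals $\log d_l+O(\log N)$. As $|\cC|\le N^2$, this proves \eqref{ons1}. To get \eqref{ons2}, expand $K_+$ and use $|h_+(\lambda)|\le C\log(2+|\lambda|)$.
\end{proof}

\section{The law of the scattering data}\label{sec:law}

\subsection{The ramp chain}

Put $\theta=N^{-1.9}$, $m_\pm=\lfloor P_\pm/\theta\rfloor$ and $m=m_-+m_+$. The \emph{ramp chain} is the open chain on the sites $-m_-<j\le m_+$. Its initial law $\tP$ is that of Assumptions \ref{ass}, with one change: the shape of $a_j^2$ is $\theta(m_+-j)$ for $j\ge0$ and $\theta(m_-+j)$ for $j<0$. We take $q_0(0)$ independent of the rest and uniform on $[-2\sqrt N,2\sqrt N]$.

\begin{proposition}\label{reduction}
It suffices to prove Theorems \ref{thm1} and \ref{thm2} for the ramp chain.
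\end{proposition}

The proof is in Appendix \ref{app}. From now on we work with the ramp chain.

Let $S_0$ be the Fekete set at site $0$ and time $0$, which is almost surely unique. Let $Z_l$ be the associated positions. Put $X_l=Z_l/N$, and let $\eps_l=-1$ for $l\in S_0$ and $\eps_l=+1$ otherwise. We call $\eps_l$ the \emph{side} of $l$. We label the eigenvalues uniformly at random subject to $S_0=\{1,\dots,m_-\}$. If $\|L\|\le N$, Lemma \ref{fekete}(a) gives
\begin{equation}\label{side}
\eps_lZ_l\ge-3\sqrt N .
\end{equation}

Fix a smooth $\chi:\R\to[0,1]$ which equals $1$ on $[-1,1]$ and vanishes off $[-2,2]$. We split the energy into a slow and a fast part,
\[
\varphi_\flat(\lambda)=\tfrac12\lambda^2\chi(\lambda/N^{0.1}),\qquad\varphi_\sharp(\lambda)=\tfrac12\lambda^2-\varphi_\flat(\lambda).
\]
Let $\Omega=\{(\lambda,X):|X|\le1+|\lambda|^3\}$ and $\Omega_\pm=\Omega\cap\{\pm X>0\}$. Define
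\begin{gather*}
f_N=\frac1N\sum_l\delta_{(\lambda_l,X_l)},\qquad
E_N^\pm=\frac1N\sum_{\eps_l=\pm1}\varphi_\flat(\lambda_l)\mathbf 1_\Omega(\lambda_l,X_l),\\
e_N^-=\frac1N\tr\Pi_0\varphi_\sharp(L(0)),\qquad e_N^+=\frac1N\tr(1-\Pi_0)\varphi_\sharp(L(0)).
\end{gather*}
Since $\varphi_\sharp\ge0$ and $\tr\varphi_\sharp(L)$ is conserved, for all $k,s$ we have
\begin{equation}\label{fast}
-e_N^-\le N^{-1}J_{k,s}(\varphi_\sharp)\le e_N^+ .
\end{equation}

\subsection{Comparison with independent data}

Let $\PP^0$ be the law under which the pairs $(\lambda_l,Z_l)$ are independent, with densities
\[
\nu_{\eps_l}(\lambda)\cdot\theta e^{-\theta(\eps_lZ+3\sqrt N)}\,\mathbf 1\{\eps_lZ\ge-3\sqrt N\}.
\]
Under $\PP^0$ the mean of $f_N$ converges to $n(\lambda,X)\,d\lambda\,dX$. Any such family of pairs determines a state of the chain, by \eqref{Z} with $S=\{1,\dots,m_-\}$ and by (F1). Let $\mathcal A$ be the event that this $S$ is a Fekete set of that state and that $|q_0|\le2\sqrt N$. Put
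\[
\mathcal F=\sum_{i\ne l,\ \eps_i=\eps_l}K_{\eps_l}(\lambda_i,\lambda_l).
\]

\begin{proposition}\label{density}
There is a constant $c_N>0$ such that, on the event $\|L\|\le N^{0.52}$,
\[
\frac{d\tP}{d\PP^0}=c_N\mathbf 1_{\mathcal A}\exp\Big(\theta\mathcal F+\sum_l\beta_{\eps_l}\varphi_\sharp(\lambda_l)-N\sum_\pm\beta_\pm e_N^\pm+O(N^{0.6})\Big).
\]
\end{proposition}

\begin{proof}
A Gamma variable $a_j^2$ of shape $P$ and rate $\beta$ contributes the factor $\exp(-\beta a_j^2-P(q_{j+1}-q_j))$ to the density in $(q,p)$. After summation by parts, the terms $P(q_{j+1}-q_j)$ of the ramp add up to
\[
\theta\sum_{j\ge1}(q_j-q_0)+\theta\sum_{j\le0}(q_0-q_j).
\]
So on $|q_0|\le2\sqrt N$ the density of $\tP$ is proportional to
\[
e^{\theta(m_+-m_-)q_0}\Big(\frac{\tau_{m_+}}{\tau_0^2}\Big)^{\theta}\exp\big(-\tr\Pi_0V_-(L)-\tr(1-\Pi_0)V_+(L)\big).
\]
For fixed $S_0$, the change of variables to $(\lambda,Z)$ has constant Jacobian, by (F1) and \eqref{Z}. The first factor is $e^{O(\sqrt N)}$. In the second factor, $1\le\tau_0/W(S_0)\le2^m$ and $\theta m=O(1)$. So we may replace $\tau_0$ by $W(S_0)$ at the cost of a bounded factor. By \eqref{Z},
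\[
\frac{\tau_{m_+}}{W(S_0)^2}=\Delta(S_0)^2\,\Delta(S_0^c)^2\,e^{-\sum_l\eps_lZ_l}.
\]
In the third factor, apply Lemma \ref{fekete}(b) to $\varphi_\flat$ with $R=N^{0.1}$, and to the linear function with $R=N^{0.52}$. The exponent becomes
\[
-\sum_l\big(V_{\eps_l}-\beta_{\eps_l}\varphi_\sharp\big)(\lambda_l)-N\sum_\pm\beta_\pm e_N^\pm+O(N^{0.6}).
\]
Finally, \eqref{TBA} says that $e^{-V_\pm}$ is proportional to $\nu_\pm e^{-2P_\pm h_\pm}$, and $P_\pm=\theta(m_\pm-1)+O(\theta)$. Hence
\[
\Delta(S_0)^{2\theta}\Delta(S_0^c)^{2\theta}\prod_le^{-V_{\eps_l}(\lambda_l)}=\mathrm{const}\cdot e^{\theta\mathcal F+O(\log N)}\prod_l\nu_{\eps_l}(\lambda_l).\qedhere
\]
\end{proof}

\section{The macroscopic limit on the good set}\label{sec:limit}

Let $B_R$ be the set of indices $l$ with $|\lambda_l|\le R$ and $|X_l|\le R$. Given constants $C_0,C_1,\dots$, the \emph{good set} $\fG_N$ consists of the initial states with the following properties.
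\begin{enumerate}
\item[(G1)] $\|L\|\le N^{0.52}$ and $\sum_l\log(1/d_l)\le N^{1.95}$.
\item[(G2)] $f_N(\Omega)+\sum_\pm(E_N^\pm+e_N^\pm)\le C_0$.
\item[(G3)] For each integer $R\ge1$, list the eigenvalues with index in $B_R$ as $\mu_1<\dots<\mu_r$, and put $g_i=\log^+\frac1{N(\mu_{i+1}-\mu_i)}$. Then $r+\sum_ig_i\le C_RN$.
\end{enumerate}
Nothing in this section is random. We first control the singularity of the logarithm.

\begin{lemma}\label{UI}
On $\fG_N$, for each $R$ and every index $i$,
\begin{equation}\label{U1}
\sum_{l\in B_R\setminus\{i\}}\log^+\frac1{|\lambda_l-\lambda_i|}\le C_R'N+2\log\frac1{d_i}.
\end{equation}
Moreover
\begin{equation}\label{U2}
\lim_{\delta\to0}\limsup_{N\to\infty}\ \sup_{\fG_N}\ \frac1{N^2}\sum_{i\ne l\in B_R}\log^+\frac\delta{|\lambda_l-\lambda_i|}=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu_{b+1}<\mu_{b+2}<\dots$ be the points of the list in (G3) that lie strictly to the right of $\lambda_i$. The points to the left are treated in the same way. The point $\mu_{b+1}$ contributes at most $\log(1/d_i)$. For $j\ge2$, the distance $\mu_{b+j}-\lambda_i$ exceeds the sum of the last $\lfloor j/2\rfloor$ gaps before $\mu_{b+j}$. The inequality of arithmetic and geometric means gives
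\begin{equation}\label{amgm}
\log\frac1{\mu_{b+j}-\lambda_i}\le\log\frac{3N}j+\frac3j\sum_{j/2\le j'<j}g_{b+j'} .
\end{equation}
So the terms with $2\le j\le M$ contribute at most $\sum_{j\le M}\log^+(3N/j)+3\sum_{j'<M}g_{b+j'}$. This proves \eqref{U1}.

Now take $M=\eta N$ with $\eta$ small, and sum over $i\in B_R$. By (G1) and (G3), the terms with $j\le\eta N$ add up to at most $C\eta\log(1/\eta)N^2+o(N^2)$. By \eqref{amgm}, the terms of \eqref{U2} with $j>\eta N$ vanish once $\delta<\frac\eta3e^{-3C_R/\eta}$. This proves \eqref{U2}.
\end{proof}

Fix $(x,t)$ and put $k=\lfloor xN\rfloor$, $s=tN$. Let $S$ be a Fekete set at site $k$ and time $s$, with positions $Z_l'$. Let $\cC$ be the symmetric difference of $S$ and $S_0$. It is the set of solitons that cross the segment, and $\sum_{\cC}\eps_l=k$. By (F2) and \eqref{Z} we have the exact relation
\begin{equation}\label{exact}
\frac{Z_l'}N=X_l+t\lambda_l-U_l,\qquad U_l=\frac2N\sum_{i\in\cC\setminus\{l\}}\eps_i\log|\lambda_l-\lambda_i| .
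\end{equation}

\begin{proposition}\label{limit}
Consider states in $\fG_N$, along a sequence $N\to\infty$, such that $f_N\to f$ vaguely, $H(f)<\infty$, and
\[
E_N^\pm\to\frac12\iint_{\Omega_\pm}\lambda^2f+v_\pm^\flat .
\]
Then $v^\flat_\pm\ge0$ and $|\cC|=O(N)$. Along a subsequence,
\[
\frac{q_k(s)}N\to\xi,\qquad\frac{J_{k,s}(\varphi)}N\to\int\varphi\sigma\quad(\varphi\in\mathcal T),\qquad\frac{J_{k,s}(\varphi_\flat)}N\to\frac12\int\lambda^2\sigma+v,
\]
where $(\xi,\sigma)$ solves \eqref{SR} and $-v_-^\flat\le v\le v_+^\flat$.
\end{proposition}

\begin{proof}
\emph{Step 1: tightness.} Expanding $\log W$ around $S_0$ shows that $\cC$ minimizes
\begin{equation}\label{energy}
\mathcal E(\cC')=\frac1N\sum_{l\in\cC'}\eps_l(X_l+t\lambda_l)-\frac1{N^2}\sum_{i\ne l\in\cC'}\eps_i\eps_l\log|\lambda_i-\lambda_l|
\end{equation}
among the sets $\cC'$ with $\sum_{\cC'}\eps_l=k$. Since $H(f)<\infty$, the measure $f$ has infinite mass on both sides of $X=0$. So for a large fixed $R$ we can form $\cC'$ from $|k|$ indices in $B_R$ on the side $\sgn k$. By \eqref{U1} and (G1) this set has bounded $\mathcal E$. Thus $\mathcal E(\cC)\le C$. Using \eqref{ons2}, \eqref{side} and (G1), we get
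\[
\sum_{l\in\cC}\big(|X_l|-C(1+|\lambda_l|)\big)\le CN .
\]
Take $R$ large. A point outside $\Omega$ whose index is not in $B_R$ satisfies $2C(1+|\lambda_l|)+\lambda_l^2\le|X_l|$. Over all the other points, $\sum(1+\lambda_l^2)=O(N)$ by (G2) and (G3). Therefore
\begin{equation}\label{tight}
\frac1N\sum_{l\in\cC}\big(1+\lambda_l^2+|X_l|\big)\le C .
\end{equation}
Pass to a subsequence along which $N^{-1}\sum_{\cC}\delta_{(\lambda_l,X_l)}$ converges weakly to a measure $\gamma\le f$. Since $f$ does not charge the line $X=0$, \eqref{side} shows that $N^{-1}\sum_\cC\eps_l\delta_{\lambda_l}$ converges to
\[
\sigma(\lambda)=\int\sgn(X)\,\gamma(\lambda,X)\,dX .
\]
By \eqref{tight} this convergence holds against continuous functions of at most linear growth. Lemma \ref{fekete}(b), applied at both ends of the segment, gives $N^{-1}J_{k,s}(\varphi)\to\int\varphi\sigma$ for $\varphi\in\mathcal T$.

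\emph{Step 2: $\sigma\in\mathcal S$.} The moment condition follows from \eqref{tight}. It remains to bound the integral of $\log^+(1/r)$ against $\gamma(\mu,X)$, where $r=|\lambda-\mu|$, uniformly in $\lambda$. Where $|X|>r^{-1/2}$ we use $\log^+(1/r)\le2|X|$ and \eqref{tight}. For the rest, put $F=\frac14\log^+(1/r)\mathbf 1\{|X|\le r^{-1/2}\}$. Young's inequality gives
\[
\iint Ff\le H(f)+\iint n\,(e^F-1)\le H(f)+C\int_0^1r^{-3/4}\,dr .
\]

\emph{Step 3: the potentials.} Let $U^\delta(\lambda)=2\int\log\max(|\lambda-\mu|,\delta)\,\sigma(\mu)\,d\mu$. We claim that for every $R$,
\begin{equation}\label{pot}
\lim_{\delta\to0}\limsup_{N\to\infty}\frac1N\sum_{l\in B_R}|U_l-U^\delta(\lambda_l)|=0 .
\end{equation}
If we truncate the logarithm in $U_l$ in the same way, the result differs from $U^\delta(\lambda_l)$ by $o(1)$, uniformly on $B_R$, by Step 1. The truncation changes the sum in \eqref{pot} by at most
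\[
\frac2{N^2}\sum_{l\in B_R}\sum_{i\in\cC\setminus\{l\}}\log^+\frac\delta{|\lambda_l-\lambda_i|}.
\]
Let $R'>R$. The terms with $i\in B_{R'}$ are negligible by \eqref{U2}. By \eqref{tight} there are at most $CN/R'$ other indices $i$. By \eqref{U1} and (G1) they contribute $O(1/R')+o(1)$. Letting $R'\to\infty$ proves \eqref{pot}.

\emph{Step 4: the scattering relation.} Put $\xi_N=q_k(s)/N$. By \eqref{exact} and Lemma \ref{fekete}(a), uniformly in $l$,
\begin{equation}\label{cut}
\begin{aligned}
X_l&\le\xi_N-t\lambda_l+U_l+o(1)&&\text{if } l\in S,\\
X_l&\ge\xi_N-t\lambda_l+U_l-o(1)&&\text{if } l\notin S.
\end{aligned}
\end{equation}
Suppose $\xi_N\to\pm\infty$ along a subsequence. By \eqref{pot} and \eqref{cut}, all but $o(N)$ of the indices in $B_R$ on the side $\pm$ then belong to $\cC$, for every $R$. This gives $\gamma$ infinite mass, contrary to \eqref{tight}. So we may assume $\xi_N\to\xi$.

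Let $f_S\le f$ be the vague limit of $N^{-1}\sum_S\delta_{(\lambda_l,X_l)}$, and let $D^\delta=\xi-t\lambda+U^\delta$. By \eqref{pot} and \eqref{cut}, the integrals of $(X-D^\delta)_+f_S$ and $(D^\delta-X)_+(f-f_S)$ over any bounded set tend to $0$ with $\delta$. Also $D^\delta\to D$ almost everywhere. Since $f$ has a density, Fatou's lemma gives $f_S=f\mathbf 1\{X<D\}$. The corresponding limit for $S_0$ is $f\mathbf 1\{X<0\}$. Their difference is $\sgn(X)\gamma$, and integration in $X$ gives \eqref{SR}.

\emph{Step 5: the energy.} By Lemma \ref{fekete}(b),
\[
N^{-1}J_{k,s}(\varphi_\flat)=N^{-1}\sum_{l\in\cC}\eps_l\varphi_\flat(\lambda_l)+o(1).
\]
Fix $M$. The terms with $|\lambda_l|\le M$ converge to $\frac12\int_{-M}^M\lambda^2\sigma$. Terms with $|\lambda_l|>M$ outside $\Omega$ have $\lambda_l^2\le|X_l|/M$, so they contribute $O(1/M)$. The remaining terms on the side $\pm$ have the sign $\pm$. Their sum has modulus at most
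\[
E_N^\pm-\frac12\iint_{\Omega_\pm\cap\{|\lambda|\le M\}}\lambda^2f+o(1).
\]
Letting $M\to\infty$ gives $v_\pm^\flat\ge0$ and the last assertion.
\end{proof}

\begin{lemma}\label{unique}
If $(\xi,\sigma)$ and $(\xi',\sigma')$ solve \eqref{SR} for the same $f$, $x$ and $t$, then $\sigma=\sigma'$.
\end{lemma}

\begin{proof}
Since $f\ge0$, we have $(\sigma-\sigma')(D-D')\ge0$. The function $\zeta=\sigma-\sigma'\in\mathcal S$ has integral zero, so integration gives $\iint\log|\lambda-\mu|\,\zeta(\lambda)\zeta(\mu)\ge0$. The logarithmic kernel is strictly negative definite on such functions. Hence $\zeta=0$.
\end{proof}

\section{Probabilistic estimates and proofs of the theorems}\label{sec:prob}

\subsection{Exponential estimates for the scattering data}

\begin{proposition}\label{prob}
\begin{enumerate}
\item[(i)] For every $A>0$ one can choose $C_0,C_1,\dots$ so that $\tP(\fG_N^c)\le e^{-AN}$ for large $N$.
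\item[(ii)] Let $F\in C_c(\R^2)$ and $0\le b_\pm<\beta_\pm$. Put $G=F+\frac12\lambda^2\sum_\pm b_\pm\mathbf 1_{\Omega_\pm}$. Then
\[
\limsup_{N\to\infty}\frac1N\log\widetilde{\mathbb E}\Big[\mathbf 1_{\fG_N}\,e^{N(\int F\,df_N+\sum_\pm b_\pm(E_N^\pm+e_N^\pm))}\Big]\le\iint n\,(e^G-1).
\]
\item[(iii)] Let $H(f)<\infty$ and $v\in\R$. There are events $\cB_N$ with
\[
\tP(\cB_N)\ge e^{-N(H(f)+c(v)+o(1))}
\]
on which, uniformly, $f_N\to f$ vaguely and $E_N^\pm\to\frac12\iint_{\Omega_\pm}\lambda^2f$. On $\cB_N$ all eigenvalues satisfy $|\lambda_l|\le\log N$, with one exception if $v\ne0$. The exceptional soliton has
\begin{equation}\label{bullet}
\eps_l=\sgn v,\qquad \eps_lX_l\in[1,2],\qquad-\eps_l\lambda_l-\sqrt{2|v|N}\in[0,1].
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the bound in (iii), with an extra factor $c_N$.} Suppose first that $f/n$ is bounded, and equals $1$ off a compact subset of $\{X\ne0\}$. Let $\PP^f$ be the product law obtained from $\PP^0$ by multiplying the density of each pair by $(f/n)(\lambda_l,X_l)\mathbf 1\{\eps_lZ_l\ge\sqrt N\}$ and normalizing. If $v\ne0$, give one pair the uniform law on the rectangle \eqref{bullet} instead. The normalizing constant on the side $\pm$ is
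\[
1+\frac{\theta N}{P_\pm}\iint_{\pm X>0}(f-n)+o(\theta N).
\]
By Chebyshev's inequality, the following hold in $\PP^f$-probability: $f_N\to f$, $E_N^\pm\to\frac12\iint_{\Omega_\pm}\lambda^2f$, and
\[
\frac1N\log\frac{d\PP^f}{d\PP^0}\to H(f)+c(v).
\]
The term $c(v)$ comes from the exceptional pair, since $\log\nu_\pm=-V_\pm+O(\log(2+|\lambda|))$ by \eqref{TBA}.

With probability tending to one we also have three more properties. All ordinary eigenvalues satisfy $|\lambda_l|\le\log N$. All $d_l$ are at least $N^{-4}$. Some $Z_l$ lies in $[-\frac32\sqrt N,-\sqrt N]$. Take $t=0$ in \eqref{energy}. By \eqref{ons2}, every nonempty $\cC'$ with $\sum_{\cC'}\eps_l=0$ then satisfies
\[
N^2\mathcal E(\cC')\ge|\cC'|\big(\sqrt N-C\log N\big)>0 .
\]
So $\{1,\dots,m_-\}$ is the Fekete set, and Lemma \ref{fekete}(a) gives $|q_0|\le2\sqrt N$. Thus $\mathcal A$ holds.

Under $\PP^f$ an ordinary eigenvalue has density $\nu_\pm(1+O(\theta N))$. The kernels $K_\pm$ are centered and square integrable. So the ordinary eigenvalues contribute to $\mathcal F$ a term with mean $O(m^2\theta^2N^2)=O(N^2)$ and variance $O(m^3)$. The exceptional one contributes $O(m\log N)$. Hence $\theta\mathcal F=O(N^{0.95})$ in probability. Only the exceptional eigenvalue is in the support of $\varphi_\sharp$, so Lemma \ref{fekete}(c) gives
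\[
\sum_l\beta_{\eps_l}\varphi_\sharp(\lambda_l)-N\sum_\pm\beta_\pm e_N^\pm=o(1).
\]
Proposition \ref{density} now yields events as in (iii) with
\begin{equation}\label{lowc}
\tP(\cB_N)\ge c_N\,e^{-N(H(f)+c(v)+o(1))}.
\end{equation}

For general $f$, let $f^{(M)}=\min(f,Mn)$ on $\{|\lambda|\le M,\ 1/M\le|X|\le M\}$, and $f^{(M)}=n$ elsewhere. Then $H(f^{(M)})\le H(f)$, $f^{(M)}\le f+n$ and $f^{(M)}\to f$ almost everywhere. Young's inequality shows that $\iint_\Omega\lambda^2f<\infty$. Letting $M$ grow slowly with $N$ gives \eqref{lowc} for $f$. The case $f=n$, $v=0$ shows that $c_N\le e^{o(N)}$.

\emph{Step 2: domination by a product law.} Let $\eta=\min_\pm(\beta_\pm-b_\pm)$. Let $\PP^\eta$ be obtained from $\PP^0$ by multiplying the density of each $\lambda_l$ by $e^{(\beta_{\eps_l}-\eta)\varphi_\sharp}$ and normalizing. Since $\varphi_\sharp$ vanishes for $|\lambda|\le N^{0.1}$, the product of the normalizing constants tends to $1$. We have $N(e_N^-+e_N^+)=\sum_l\varphi_\sharp(\lambda_l)$. Proposition \ref{density} and \eqref{ons1} therefore give, on $\|L\|\le N^{0.52}$,
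\begin{equation}\label{dom}
e^{N\sum_\pm b_\pm e_N^\pm}\,d\tP\le c_N\,e^{o(N)}\prod_ld_l^{-\theta}\ d\PP^\eta .
\end{equation}
Under $\PP^\eta$ each $\lambda_l$ has bounded density, and each $(\lambda_l,X_l)$ has density at most $C\theta N$.

\emph{Step 3: property (G1).} The entries of $L$ have Gaussian tails, so $\tP(\|L\|>N^{0.52})\le e^{-N^{1.01}}$. Each $d_l^{-1}$ is at most the product of $\max(1,1/\mathrm{gap})$ over the adjacent gaps of the spectrum. Ordering the eigenvalues and integrating over the gaps gives
\[
\mathbb E^\eta\Big[\mathbf 1\{\|L\|\le N\}\prod_ld_l^{-1/4}\Big]\le m!\,(CN)^m=e^{o(N^{1.95})}.
\]
By \eqref{dom} and Markov's inequality, (G1) fails with superexponentially small probability. On (G1) we have $\prod d_l^{-\theta}\le\exp(N^{0.05})$. So \eqref{dom} gives $\frac12\le c_Ne^{o(N)}$. Hence $c_N=e^{o(N)}$, and (iii) follows from \eqref{lowc}.

\emph{Step 4: (ii) and (G2).} By \eqref{dom}, the expectation in (ii) is at most $e^{o(N)}\prod_l\mathbb E^\eta e^{G_l}$, where $G_l=(F+b_{\eps_l}\varphi_\flat\mathbf 1_\Omega)(\lambda_l,X_l)$. This uses only (G1). We have
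\[
\frac1N\log\prod_l\mathbb E^\eta e^{G_l}\le\frac1N\sum_l\mathbb E^\eta(e^{G_l}-1)\longrightarrow\iint n\,(e^G-1).
\]
The convergence is dominated, because $b_\pm\varphi_\flat+(\beta_\pm-\eta)\varphi_\sharp\le(\beta_\pm-\eta)\lambda^2/2$. This proves (ii). The same computation with $F=\mathbf 1_\Omega$ and $b_\pm=\beta_\pm/2$ shows that (G2) fails with probability at most $e^{-(A+1)N}$ if $C_0$ is large.

\emph{Step 5: property (G3).} Under $\PP^\eta$, the probability that the list in (G3) has $r$ points, located in $d\mu_1\cdots d\mu_r$, is at most $(CRN)^rd\mu_1\cdots d\mu_r$. The gaps add up to at most $2R$. So for any $\Lambda\ge1$,
\[
\mathbb E^\eta e^{(r+\sum g_i)/2}\le1+2R\,e^{2R\Lambda N}\sum_{r\ge1}(CRN)^r\Big(\int_0^\infty e^{-\Lambda Ny}\max\big(1,(Ny)^{-1/2}\big)\,dy\Big)^{r-1}.
\]
The integral is at most $3/(N\sqrt\Lambda)$. For $\Lambda$ large, depending on $R$, the right side is at most $e^{C_R''N}$. By \eqref{dom} we can choose $C_R$ so that the $R$-th condition in (G3) fails, on (G1), with probability at most $e^{-(A+R)N}$. Summing over $R$ proves (i).
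\end{proof}

\subsection{The upper bounds}

\begin{proposition}\label{upper}
Fix finitely many points $(x_i,t_i)$. Let $\cB_N$ be events with
\[
\limsup_{N\to\infty}N^{-1}\log\tP(\cB_N)\ge-A>-\infty .
\]
Then there are $f$ and $v_\pm\ge0$ with
\begin{equation}\label{cost}
H(f)+\beta_-v_-+\beta_+v_+\le A,
\end{equation}
and states in $\cB_N$ along a subsequence, for which the following holds at each $(x_i,t_i)$:
\[
\frac{q_k(s)}N\to\xi,\qquad\frac{J_{k,s}(\varphi)}N\to\int\varphi\sigma\quad(\varphi\in\mathcal T),\qquad\frac{J_{k,s}(\lambda^2/2)}N\to\frac12\int\lambda^2\sigma+v .
\]
Here $(\xi,\sigma)$ solves \eqref{SR} for $f$ at that point, and $-v_-\le v\le v_+$.
\end{proposition}

\begin{proof}
Choose the good set so that $\tP(\fG_N^c)\le e^{-(A+1)N}$. On $\fG_N$ the triple $Y_N=(f_N,\,E_N^-+e_N^-,\,E_N^++e_N^+)$ stays in a fixed compact metrizable set, for the vague topology. By compactness there is a point $(f,y_-,y_+)$ such that each of its neighborhoods $\mathcal U$ satisfies
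\[
\limsup_{N\to\infty}N^{-1}\log\tP\big(\cB_N\cap\fG_N\cap\{Y_N\in\mathcal U\}\big)\ge-A .
\]
Markov's inequality and Proposition \ref{prob}(ii) give, for all $F$ and $b_\pm$ as there,
\begin{equation}\label{dual}
\int F\,df+\sum_\pm b_\pm y_\pm-\iint n\,(e^G-1)\le A .
\end{equation}
With $b_\pm=0$, the supremum of the left side over $F$ is $H(f)$. So $H(f)\le A$ and $f$ has a density. Therefore \eqref{dual} extends to bounded Borel functions $F$ of compact support. Take
\[
F=F_0-\tfrac12\lambda^2\,\mathbf 1\{|\lambda|\le M\}\sum_\pm b_\pm\mathbf 1_{\Omega_\pm}.
\]
Let $M\to\infty$, then optimize over $F_0$, and finally let $b_\pm\to\beta_\pm$. This gives \eqref{cost} with $v_\pm=y_\pm-\frac12\iint_{\Omega_\pm}\lambda^2f$.

Now pick states in $\cB_N\cap\fG_N$ along a subsequence such that $Y_N\to(f,y_-,y_+)$ and $e_N^\pm$ converge. The remaining claims follow from Proposition \ref{limit} and \eqref{fast}.
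\end{proof}

Apply this to the event that the vector of Theorem \ref{thm2} lies in a given closed set. The limit vector lies in that set. By Lemma \ref{unique} and \eqref{cost}, its rate is at most $A$. This is the upper bound of Theorem \ref{thm2}.

For Theorem \ref{thm1}, let $(\xi,\sigma)$ solve \eqref{SR} at $(x,1)$. Apply Jensen's inequality in $X$, on the interval between $0$ and $D(\lambda)$. It gives $I(\xi,\sigma)\le H(f)$. Also $c(v)\le\beta_-v_-+\beta_+v_+$ and $q_0(0)=o(N)$. So the limit of $O_N$ in Proposition \ref{upper} satisfies $\cI\le A$. This is the upper bound of Theorem \ref{thm1}.

\subsection{The lower bounds}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $H(f)<\infty$. Take the events $\cB_N$ of Proposition \ref{prob}(iii) with $v=0$. Intersect them with a good set whose complement has probability at most $e^{-(H(f)+1)N}$. The lower bound on their probability is unchanged. In particular they are nonempty, so Proposition \ref{limit} produces a solution of \eqref{SR} at every $(x,t)$.

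By Lemma \ref{unique}, all subsequential limits give the same $\sigma$. Hence $N^{-1}J_{\lfloor xN\rfloor,tN}(\varphi)\to\int\varphi\,\sigma^f_{x,t}$, uniformly on these events. This is the lower bound.

It remains to show that the level sets are compact. Let $z^{(j)}$ be vectors with rate at most $A$. By the lower bound we can let $j(N)\to\infty$ and $\delta_N\to0$ so slowly that the random vector is within $\delta_N$ of $z^{(j(N))}$ with probability at least $e^{-N(A+o(1))}$. Proposition \ref{upper} then shows that a subsequence of $z^{(j)}$ converges to a vector with rate at most $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\sigma\in\mathcal S$ with $\int\sigma=x$ and $I(\xi,\sigma)<\infty$, and let $v\in\R$. Define $f(\lambda,X)=\sigma(\lambda)/D(\lambda)$ for $X$ between $0$ and $D(\lambda)$, and $f=n$ elsewhere. Then $H(f)=I(\xi,\sigma)$, and $(\xi,\sigma)$ solves \eqref{SR} at $(x,1)$.

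We check that it is the only solution. By Lemma \ref{unique}, any other has the form $(\xi',\sigma)$, so that $D'=D+\xi'-\xi$. The mean of $|D(\lambda)+\lambda|$ over $[y,y+1]$ is $O(\log(2+|y|))$. So both $\{D>0\}$ and $\{D<0\}$ have positive measure. If $\xi'>\xi$, then $\int_0^{D'}f\,dX>\sigma$ on the first set. If $\xi'<\xi$, then $\int_0^{D'}f\,dX<\sigma$ on the second. Hence $\xi'=\xi$.

Take the events of Proposition \ref{prob}(iii) for $f$ and $v$, and intersect them with a good set whose complement is much less likely. Proposition \ref{limit} applies with $v_\pm^\flat=0$. Uniformly on these events,
\[
\frac{q_k(N)}N\to\xi,\qquad\frac{J_{k,N}(\varphi_i)}N\to\int\varphi_i\sigma,\qquad\frac{J_{k,N}(\varphi_\flat)}N\to\frac12\int\lambda^2\sigma .
\]
If $v=0$ then $J_{k,N}(\varphi_\sharp)=0$. Otherwise let $l$ be the soliton \eqref{bullet}. It has $d_l=1$. It also has $U_l=O(\log N)$, because $|\cC|=O(N)$. By \eqref{exact}, $Z_l'\sim-\eps_l\sqrt{2|v|}\,N^{3/2}$, whereas $q_k(N)=O(N)$. Lemma \ref{fekete}(a) shows that $l\in\cC$. Lemma \ref{fekete}(c), applied at both ends of the segment, gives
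\[
N^{-1}J_{k,N}(\varphi_\sharp)=N^{-1}\eps_l\varphi_\sharp(\lambda_l)+o(1)\to v .
\]
So $O_N$ converges to $(\xi,\int\varphi_i\sigma,\frac12\int\lambda^2\sigma+v)$ on events of probability at least $e^{-N(I(\xi,\sigma)+c(v)+o(1))}$. This is the lower bound. Compactness of the level sets follows as in the previous proof.
\end{proof}

\section{Nonlinear dispersion relations and the fluctuation symmetry}\label{sec:NDR}

We first recall why \eqref{SR} is the kinetic equation. Suppose that $\xi$ and $\sigma$ depend smoothly on $(x,t)$. Let $\rho=\partial_x\sigma$ be the density of states and $\rho v^{\rm eff}=-\partial_t\sigma$ its flux. Then $\partial_t\rho+\partial_x(\rho v^{\rm eff})=0$. Put $\vartheta(\lambda)=f(\lambda,D(\lambda))$. Where $\vartheta>0$, differentiation of \eqref{SR} gives
\begin{align*}
\frac{\rho(\lambda)}{\vartheta(\lambda)}-2\int\log|\lambda-\mu|\,\rho(\mu)\,d\mu&=\partial_x\xi,\\
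\frac{(\rho v^{\rm eff})(\lambda)}{\vartheta(\lambda)}-2\int\log|\lambda-\mu|\,(\rho v^{\rm eff})(\mu)\,d\mu&=\lambda-\partial_t\xi .
\end{align*}
These are the nonlinear dispersion relations of the gas, in lattice coordinates. Eliminating $\vartheta$ gives the collision rate equation of \cite{DoyToda,Spohn}.

In a condensate such as that of \cite{MP}, the first term on each line is absent. Here this would mean $\vartheta=\infty$, which is impossible when $H(f)<\infty$. In this sense a thermal lattice cannot form a macroscopic condensate at exponential cost.

\begin{proof}[Proof of Corollary \ref{cor}]
1. A good rate function has a zero $o$. By the lower bound, there are $\delta_N\to0$ such that the events $\{|O_N-o|<\delta_N\}$ satisfy the hypothesis of Proposition \ref{upper} with $A=0$. Then $f=n$ and $v_\pm=0$. So $o$ comes from a solution of \eqref{SR} with $f=n$, which is the equation $\sigma=n_{\sgn D}D$. Lemma \ref{unique} determines $\sigma$. Since $n>0$, this determines $D$, and hence $\xi$.

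2. Let $\int\sigma=0$ and put $\sigma^*(\lambda)=-\sigma(-\lambda)$. The pair $(-\xi,\sigma^*)$ has $D^*(\lambda)=-D(-\lambda)$. As $n_\pm$ are even, $I(-\xi,\sigma^*)$ is the integral \eqref{I} with $n_+$ and $n_-$ exchanged. Therefore
\[
I(-\xi,\sigma^*)=I(\xi,\sigma)+\int\sigma\log\frac{n_+}{n_-}+\int D\,(n_--n_+).
\]
Insert \eqref{TBA} and \eqref{D}. The logarithmic potentials cancel, and $\int\sigma=\int\lambda n_\pm=0$. So the last two integrals add up to
\[
\tfrac12(\beta_--\beta_+)\int\lambda^2\sigma+(P_--P_+)\,\xi .
\]
Since also $c(-v)=c(v)+(\beta_--\beta_+)v$, taking the infimum over $\sigma$ proves the claim.
\end{proof}

\appendix

\section{Reduction to the ramp chain}\label{app}

\begin{proof}[Proof of Proposition \ref{reduction}]
Put $\ell=\lfloor N^{1.55}\rfloor$. We show that, up to superexponentially rare errors, the observables depend only on the data in $[-\ell,\ell]$. We then compare the two laws of these data.

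\emph{Locality.} Let $r\ge\ell$. Consider two open chains that contain $[-r,r]$ and have the same initial data there. Suppose that their Lax matrices $L,L'$ have initial entries at most $Cr^{0.33}$. By isospectrality, $\|L(s)\|$ and $\|L'(s)\|$ are $O(r^{0.33})$ at all times.

Let $\delta_i(s)$ be the largest difference between the $a_j(s)$ and $p_j(s)$ of the two chains over $|j|\le i$. The equations for $(a,p)$ are quadratic and couple only neighbors. So for $i\le r-2$,
\[
\delta_i(s)\le Cr^{0.33}\Big|\int_0^s\delta_{i+1}(s')\,ds'\Big| .
\]
For $|s|\le CN$ we have $r^{0.33}|s|=O(r^{0.98})$. Iterating about $r/2$ times gives $\delta_{\lfloor r/2\rfloor}(s)\le e^{-r}$ for large $N$. This controls the displacement, the momentum and the energy.

Now let $\varphi\in C_c^\infty(\R)$. Since $\varphi$ is operator Lipschitz, we may change $L'(s)$ so that it agrees with $L(s)$ on $|j|\le r/2$. This changes $\varphi(L'(s))$ by $O(e^{-r})$. By Jackson's theorem, on an interval of length $O(r^{0.33})$ the function $\varphi$ is within $O(r^{-10})$ of a polynomial of degree at most $r/8$. The entries of that polynomial with indices $O(N)$ are the same for both matrices. Hence all the observables in Theorems \ref{thm1} and \ref{thm2} differ by $O(1/r)$ between the two chains.

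For the infinite lattice, $|p_j|$ and $a_j$ are at most $\max(\ell,|j|)^{0.33}$ for all $j$, except on an event of probability at most $e^{-N^{1.01}}$. Compare the chains on $[-r,r]$ and $[-2r,2r]$ for $r=\ell,2\ell,4\ell,\dots$, and sum the errors. The limit is the infinite solution. Its Lax matrix is essentially self-adjoint by Carleman's criterion, so the entries of $\varphi(L)$ converge as well. Thus the observables of the infinite lattice are exponentially equivalent to those of the chain on $[-\ell,\ell]$.

For the ramp chain, all entries are at most $\ell^{0.33}$, except on an event of probability at most $e^{-N^{1.01}}$. One comparison gives the same conclusion. Exponentially equivalent vectors satisfy the same large deviation principles \cite[Thm.~4.2.13]{DZ}.

\emph{Change of measure.} On $[-\ell,\ell]$ both initial laws are products. They differ only in the shapes of the Gamma variables, by $O(\theta(1+|j|))$ at the bond $j$. Fix $p>1$. By Taylor expansion of $\log\Gamma$, the Radon--Nikodym derivative of either law with respect to the other has $p$-th moment at most
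\[
\exp(C_p\theta^2\ell^3)\le\exp(C_pN^{0.85}).
\]
By H\"older's inequality, if an event has probability $\alpha$ under one law, it has probability at most $e^{o(N)}\alpha^{1-1/p}$ under the other. Since $p$ is arbitrary, the large deviation bounds at speed $N$ are the same for both laws.
\end{proof}

\end{document}
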